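\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\tg}{\mathbf{t}}
\newcommand{\dist}{\operatorname{dist}}

\title[Network flow from competing species]
{Curvature flow with triple junctions\\ from the Lotka-Volterra competition system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that three or more equally strong species, governed by the Lotka-Volterra competition-diffusion system in the plane, form territories whose boundaries follow the curvature flow of networks in the sharp interface limit, with angles of $120^\circ$ at the triple junctions. The competition coefficient is any fixed number above a threshold, the initial data are indicator functions, and the boundaries converge in $C^1$ as long as the limit flow is smooth. This justifies, for equal strengths and large competition, the law obtained formally by Ei, Ikota and Mimura. The system is neither a gradient system nor order preserving. We construct a stationary triple junction and prove a `flatness' principle for the equation linearized around it. Generation and propagation of the network are then obtained by comparing the solution with stationary states at several scales.
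\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the motion of the boundaries between the territories of competing species. When competition between species is stronger than competition within them, and diffusion is slow, the habitat splits into regions each held by one species. With three or more species, the boundaries meet at triple junctions. Ei, Ikota and Mimura \cite{EIM} studied this situation in 1999 by simulation and, for species of nearly equal strength, derived an angle condition at the junctions by formal asymptotics. Our aim is to prove the resulting law of motion for species of equal strength, with a large but fixed competition coefficient.

\subsection{Curvature flow of networks and Allen-Cahn systems}

A network of planar curves moves by curvature if
\begin{equation}\label{P0}
(P^0)\quad
\begin{cases}
V=\kappa & \text{on each arc},\\
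\text{the three arcs meet at } 120^\circ & \text{at each junction},
\end{cases}
\end{equation}
where $V$ is the normal velocity and $\kappa$ the curvature. See Bronsard and Reitich \cite{BR} and the monograph \cite{MNPS} for its classical theory.

The usual diffuse approximation of $(P^0)$ is the Allen-Cahn system, that is, the gradient flow of an energy with a multi-well potential. Its limit was identified formally in \cite{BR}, and a symmetric stationary junction was constructed in \cite{BGS}. Convergence was proved by Laux and Simon \cite{LS} assuming convergence of the energies, and without that assumption by Fischer and Marveggio \cite{FM} for a class of potentials and well-prepared data. Recently, Laux and Takasao \cite{LT} proved global convergence to a Brakke flow for a particular Allen-Cahn system. All these proofs rest on the energy.

\subsection{The competition system, its singular limits and main result}

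We consider, for $n\ge3$ species in $\R^2$,
\begin{equation}\label{LV}
\partial_tu_i=\Delta u_i+\frac1{\e^2}\,u_i\Big(1-u_i-b\sum_{j\ne i}u_j\Big),
\qquad 1\le i\le n.
\end{equation}
There are two different singular limits. For fixed $\e$ and $b\uparrow\infty$, the supports become disjoint and one obtains a free boundary problem for the densities; see \cite{DHMP}, \cite{CTV}, \cite{CKL}, \cite{WZ}, \cite{DWZ}. For fixed $b>1$ and $\e\downarrow0$, the densities should tend to $0$ or $1$, and only the geometry remains. The second limit is our subject.

Our main result, Theorem \ref{main}, states that there is $b_0=b_0(n)$ such that, for every fixed $b\ge b_0$, this limit is $(P^0)$ on any time interval where $(P^0)$ has a smooth solution. In fact, the set where the largest density is not unique is itself a network, and it converges in $C^1$, junctions included.

\subsection{Linear vs nonlinear arguments}

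In the linear part, we construct a stationary triple junction and show that solutions of the equation linearized around it are close, on small scales, to infinitesimal rigid motions (Theorem \ref{flat}). The linearized operator is not self-adjoint, and its coefficients diverge with $b$. However, its solutions converge as $b\uparrow\infty$ to those of a scalar self-adjoint equation on the double cover of the punctured plane, for which we prove a Liouville theorem.

In the nonlinear part, $b$ is fixed and we propagate two bounds together. The first says that the solution is locally close to a stationary state. It implies that the arcs nearly move by curvature and nearly meet at $120^\circ$, and this leads to the second, a H\"older bound on their tangents. Conversely, the second bound and Theorem \ref{flat} give back the first with a better constant. No expansion to high order at the junction is needed.

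\subsection{Comparison with earlier work}

For two species, \eqref{LV} preserves an order, and its interface limit has been studied through sub and super solutions by Ei and Yanagida \cite{EY} and Hilhorst et al.\ \cite{HKMN}. For three mutually competing species this order is lost. The energy methods above do not apply either, since the Jacobian of the reaction is not symmetric. To our knowledge, Theorem \ref{main} is the first proof of a sharp interface limit with moving triple junctions for \eqref{LV}, or for any fixed reaction term which is not of gradient type.

Several of our tools are borrowed. The division into generation and propagation follows Chen \cite{Ch} and Alfaro et al.\ \cite{AHM}. The cancellation of competition terms in differences of densities is used in \cite{DHMP} and \cite{CTV}, and their cancellation in Kato's inequality is from Wang and Zhang \cite{WZ}. Lemmas \ref{seg} and \ref{absent} are simple versions of the segregation and `clean-up' estimates in \cite{CTV} and \cite{CKL}. Our blow-up arguments are modelled on Simon's proof of Schauder estimates \cite{Si}. The linearized conditions at a sharp junction appear in Tonegawa and Wickramasekera \cite{TW}. Two-valued linearizations at a triple point also occur, for an obstacle problem, in \cite{DSS}.

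\subsection{Outline of the paper}

Section \ref{sec2} states the results. Section \ref{sec3} collects the linear estimates, including the statement of the flatness principle. Generation and propagation of the network are proved in Sections \ref{sec4} and \ref{sec5}. The stationary states are constructed in Section \ref{sec6}, and the flatness principle is proved in Section \ref{sec7}. The last two sections do not depend on Sections \ref{sec4} and \ref{sec5}.

\section{Model and main results}\label{sec2}

\subsection{Networks, cones and the competition system}

A \emph{network} is a finite union of compact embedded $C^1$ curves in $\R^2$, called arcs, which meet only at their end points, exactly three at each. Closed curves are allowed. Each component of the complement is labelled by a species in $\{1,\dots,n\}$, and the two sides of an arc have different labels. The distance $\dist_{C^1}$ between two networks is the infimum of those $\eta$ for which some homeomorphism between them, respecting arcs and labels, changes points and unit tangents by at most $\eta$. We assume the following.

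\begin{itemize}
\item[(SF)] The networks $\Gamma(t)$, $0\le t\le T$, solve $(P^0)$. Their arcs have regular parametrizations which are smooth in space and time, up to the end points and up to $t=0,T$.
\end{itemize}
Smooth initial networks satisfying the compatibility conditions give such flows, for any $T$ before the first singularity; see \cite{BR}, \cite{MNPS}.

Let $\Omega_i(t)$ be the union of the components labelled $i$, and let $u^\e$ be the bounded solution of \eqref{LV} with $u_i^\e(0)=1_{\Omega_i(0)}$. The stretched function $u(t,x)=u^\e(\e^2t,\e x)$ solves
\begin{equation}\label{P}
\partial_tu=\Delta u+f(u),\qquad
f_i(u)=u_i\Big(1-u_i-b\sum_{j\ne i}u_j\Big).
\end{equation}
All solutions of \eqref{P} below take values in the invariant region $[0,1]^n$.

We write $|\phi|=\sum_i|\phi_i|$ for $\phi\in\R^n$, and $\|\cdot\|$ for supremum norms. For $X=(t,x)$ and $Y=(t',y)$, put
$$
Q_r(X)=(t-r^2,t]\times B_r(x),\qquad |X-Y|=|x-y|+|t-t'|^{1/2}.
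$$
Throughout, $\ell=(\log\e)^2$, so that $e^{-c\ell}$ is smaller than every power of $\e$.

A \emph{cone} $\C$ is a division of the plane into open sectors $\Sigma_i$, labelled by distinct species $i$, of one of three kinds: the whole plane (\emph{trivial}), two half-planes (\emph{flat}), or three sectors of $120^\circ$ with a common vertex (\emph{triod}). We denote by $v^\C$ the solution of \eqref{P} with $v_i^\C(0)=1_{\Sigma_i}$, where $\Sigma_i=\emptyset$ if $i$ is not a label of $\C$.

\subsection{Main results}

Let $\Gamma^\e(t)$ be the set of points where $\max_iu_i^\e(t,\cdot)$ is attained by more than one species. Its complement is labelled by the dominant species.

\begin{thm}\label{main}
Let $n\ge3$. There is $b_0=b_0(n)$ such that the following holds for every $b\ge b_0$ and every flow satisfying (SF). There is $C_1$ such that, for small $\e$ and $t^\e:=C_1\e^2|\log\e|\le t\le T$, the set $\Gamma^\e(t)$ is a network, and
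$$
\lim_{\e\downarrow0}\ \sup_{t^\e\le t\le T}\dist_{C^1}\big(\Gamma^\e(t),\Gamma(t)\big)=0.
$$
Moreover, for every $\eta>0$ and every $i$, we have $u_i^\e(t,x)\to1_{\Omega_i(t)}(x)$ uniformly on $\{0\le t\le T,\ \dist(x,\Gamma(t))\ge\eta\}$.
\end{thm}

\begin{rem}\rm
The threshold $b_0$ comes from compactness and is not explicit. We do not treat $1<b<b_0$, nor unequal coefficients.
\end{rem}

The proof combines three results. The first provides the local models, which we call \emph{standing waves}.

\begin{thm}\label{waves}
There are $b_0,c,C>0$, depending only on $n$, with the following properties for $b\ge b_0$.
\begin{enumerate}
\item For each cone $\C$, there is a stationary solution $U^\C$ of \eqref{P} such that $\|v^\C(t)-U^\C\|\le C(b)e^{-ct}$.
\item We have $|\nabla U^\C|\le C$. If $\C$ and $\C'$ agree in $B_r(x)$, then $|U^\C(x)-U^{\C'}(x)|\le Ce^{-cr}$.
\item We have $U_i^\C>0$ if $i$ is a label of $\C$, and $U_i^\C\equiv0$ otherwise. For two labels $i,j$, the function $U_i^\C-U_j^\C$ vanishes, with nonzero gradient, on the line containing $\partial\Sigma_i\cap\partial\Sigma_j$, and it is positive on the side of $\Sigma_i$. If $\C$ is flat with $\Sigma_i=\{z>0\}$, then $U^\C=F(z)$ with $F_i'>0>F_j'$.
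\end{enumerate}
\end{thm}

By (2), the standing waves form a compact family under locally uniform convergence.

To each $x_0$ we attach a cone $\C(x_0)$. If $\e^{-1}\Gamma(0)$ has a junction in $B_{10\ell}(x_0)$, take its tangent cone there. Otherwise take its tangent cone at a point of $B_{4\ell}(x_0)$ or, if there is no such point, the trivial cone with the label of $x_0$. In $B_{4\ell}(x_0)$, the network and the boundary of this cone differ by $O(\e\ell^2)$ in position and direction.

\begin{thm}[Generation]\label{gen}
Assume (SF) and $b\ge b_0$. There is $C_1$ such that, with $t_1=C_1|\log\e|$, for small $\e$ and all $x_0$,
$$
|u-U^{\C(x_0)}|\le\e^{0.95}\quad\text{in }[t_1-1,t_1]\times B_{2\ell}(x_0).
$$
\end{thm}

\begin{thm}[Propagation]\label{prop}
Assume (SF) and $b\ge b_0$, and let $Z(t)=\e^{-1}\Gamma^\e(\e^2t)$. For small $\e$ and $t_1\le t\le T\e^{-2}$, the set $Z(t)$ is a network, and $\dist_{C^1}(\e Z(t),\Gamma(\e^2t))\to0$ uniformly in $t$. If $\dist(x,Z(t))\ge\ell$ and species $i$ dominates at $(t,x)$, then $u(t,x)$ is within $\e^{3/4}$ of the $i$th unit vector.
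\end{thm}

\subsection{Proof of Theorem \ref{main}}

For $t\ge t^\e=\e^2t_1$, all assertions follow from Theorem \ref{prop}. For $t\le t^\e$ and $x\in\Omega_i(0)$ at distance at least $\eta/2$ from $\Gamma(0)$, compare $u^\e$ with the $i$th unit vector, which is a constant solution. By Lemma \ref{kato} below, their difference at $(t,x)$ is at most $2\exp\{t/\e^2-\eta^2/(16t)\}$, which tends to $0$ uniformly. \qed

\section{Kato inequality, planar fronts, and a `flatness' principle}\label{sec3}

In Sections \ref{sec3}--\ref{sec5}, $b\ge b_0$ is fixed and constants may depend on it, unless stated otherwise.

\subsection{Kato inequality}

For $w=w(t,x)\in[0,1]^n$, consider
\begin{equation}\label{lin}
\partial_t\phi=L_w\phi+g,\qquad
(L_w\phi)_i=\Delta\phi_i+(1-2w_i)\phi_i-b\sum_{j\ne i}(w_j\phi_i+w_i\phi_j).
\end{equation}
Since $f$ is quadratic, the difference of two solutions of \eqref{P} solves \eqref{lin} with $g=0$ and $w$ their mean. A first derivative of a solution $u$ solves it with $g=0$ and $w=u$.

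\begin{lem}[cf.\ \cite{WZ}]\label{kato}
Solutions of \eqref{lin} satisfy, in the sense of distributions,
\begin{equation}\label{katoi}
(\partial_t-\Delta)|\phi_i|\le\Big(1-b\sum_{j\ne i}w_j\Big)|\phi_i|+bw_i\sum_{j\ne i}|\phi_j|+|g_i|,
\end{equation}
and $(\partial_t-\Delta)|\phi|\le|\phi|+|g|$.
\end{lem}

\begin{proof}
The first bound is Kato's inequality. When it is summed over $i$, the terms containing $b$ cancel.
\end{proof}

\subsection{Planar fronts}\label{fronts}

Let $F(z)$ be the standing wave of a flat cone with label $1$ on $\{z>0\}$ and label $2$ on $\{z<0\}$. Let $s$ be the coordinate along the line. The sum $S=F_1+F_2$ is positive, tends to $1$ at $\pm\infty$, and satisfies $S''\le-S+\frac{b+1}2S^2$. Looking at its minimum, we get
\begin{equation}\label{Sbound}
S\ge\frac2{b+1},\qquad bS-1\ge\frac{b-1}2S.
\end{equation}

The operator $L_0=\partial_z^2+Df(F)$ is block triangular. The blocks of the species $l\ge3$ are $\partial_z^2+1-bS$, which are strictly stable by \eqref{Sbound}. In the variables $(\phi_1,-\phi_2)$, the remaining block is cooperative and irreducible, it has the positive null vector $(F_1',-F_2')$, and its limit matrices at $\pm\infty$ have eigenvalues $-1$ and $1-b$. For such an operator, zero is a simple eigenvalue, the rest of the spectrum lies in a half-plane $\operatorname{Re}\lambda\le-c<0$, and the adjoint has a positive, exponentially decaying null vector $(\psi_1,\psi_2)$; see \cite[Chapter 4, Section 5]{VVV}. Consequently, $L_0^*$ has an exponentially decaying null vector $\Psi$ with $\int\Psi\cdot F'dz=1$, and
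\begin{equation}\label{gap}
\|e^{tL_0}(1-P)\phi\|\le Ce^{-ct}\|\phi\|,\qquad P\phi=\Big(\int\Psi\cdot\phi\,dz\Big)F'.
\end{equation}
We also count the waves of trivial cones as fronts. For them \eqref{gap} holds with $F'=0$ and $P=0$.

Write $|\phi|_2=|\phi|+|\nabla\phi|+|\nabla^2\phi|+|\partial_t\phi|$.

\begin{lem}\label{frontlem}
Let $\partial_t\phi=L_F\phi+g$ in $Q_R(X)$, $R\ge100$. There is a function $h(t,s)$, with $\|h\|\le C\|\phi\|$, such that in $Q_{R/8}(X)$
$$
|\phi-hF'|_2+|F'|\,|h_t-h_{ss}|\le C\big(\|g\|+\|\nabla g\|+e^{-cR}\|\phi\|\big).
$$
\end{lem}

\begin{proof}
Write $X=(t_0,s_0,z_0)$. Take a cut-off $\chi$, supported in $Q_{0.99R}(X)$, which equals $1$ on the box where $t\ge t_0-R^2/4$ and $|s-s_0|,|z-z_0|\le R/2$. Then $\chi\phi$ solves the equation with source $\chi g+g_1$, where $g_1$ vanishes in the box. By interior estimates, $g_1$ and $\nabla g_1$ are bounded by $C(\|\phi\|+\|g\|+\|\nabla g\|)$.

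Define $h$ by $hF'=P(\chi\phi)$. Since $L_F=\partial_s^2+L_0$, we have $(h_t-h_{ss})F'=P(\chi g+g_1)$. In $Q_{R/4}(X)$, this function and its gradient obey the stated bound, because $F'$ and $\Psi$ decay exponentially. Next,
$$
(1-P)(\chi\phi)(t)=\int_0^\infty e^{\tau\partial_s^2}e^{\tau L_0}(1-P)(\chi g+g_1)(t-\tau)\,d\tau.
$$
The term with $\chi g$, and the part $\tau\ge R/100$ of the term with $g_1$, are bounded by \eqref{gap}. For $\tau\le R/100$, the function $g_1(t-\tau)$ vanishes within distance $R/4$ of the points considered. Thus $e^{\tau L_F}g_1$ is $O(e^{-cR}\|g_1\|)$ there by Lemma \ref{kato}, and so is $e^{\tau\partial_s^2}Pg_1$ by the decay of $F'$, $\Psi$ and the heat kernel. This bounds $\phi-hF'$ in $Q_{R/4}(X)$. Interior estimates for its equation, whose source is $(1-P)(\chi g+g_1)$, bound the derivatives.
\end{proof}

\subsection{A `flatness' principle}

Let $U$ be the standing wave of a triod with vertex $0$. Its \emph{rigid modes} are the functions
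$$
\xi=(a+\omega x^\perp)\cdot\nabla U,\qquad a\in\R^2,\ \omega\in\R.
$$
They satisfy $L_U\xi=0$. Fix $\mu=15/8$.

\begin{thm}\label{flat}
There are $b_0$ and $C$, depending only on $n$, such that for $b\ge b_0$ and $r\ge1$,
\begin{equation}\label{norm}
C^{-1}(|a|+|\omega|r)\le\|\xi\|_{B_r}\le C(|a|+|\omega|r).
\end{equation}
Moreover, if $\partial_t\phi=L_U\phi+g$ in $Q_R=Q_R(0,0)$ and $1\le r\le R$, then
$$
\inf_\xi\|\phi-\xi\|_{Q_r}\le C(r/R)^\mu\big(\|\phi\|_{Q_R}+bR^2\|g\|_{Q_R}\big).
$$
\end{thm}

The proof is in Section \ref{sec7}. We draw two consequences.

\begin{cor}\label{ancient}
For any standing wave $U$, bounded solutions of $\partial_t\phi=L_U\phi$ on $(-\infty,0]\times\R^2$ do not depend on $t$.
\end{cor}

\begin{proof}
Let $R\uparrow\infty$ in Theorem \ref{flat} or in Lemma \ref{frontlem}. In the second case $\phi=hF'$, where $h$ is a bounded ancient solution of the heat equation, hence constant.
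\end{proof}

\begin{prop}\label{improve}
Let $\rho=\e^{-1/100}$, with $\e$ small. Suppose that in $Q_\rho(X)$
$$
\partial_tu=\Delta u+f(u)+G,\qquad |G|+|\nabla G|\le\e^{0.9},\qquad |u-U|\le\delta_1\le\e^{1/2},
$$
for a standing wave $U$. Then there is a standing wave $\hat U$ such that
$$
|u-\hat U|\le C(\ell/\rho)^\mu\delta_1+C\rho^2\e^{0.9}\quad\text{in }Q_\ell(X).
$$
\end{prop}

\begin{proof}
If $u$ is within $C\e^{1/2}$ of a standing wave, the difference solves the equation linearized at that wave, with $|g|+|\nabla g|\le C\e^{0.9}$ at distance $1$ from the parabolic boundary. We use this without further comment.

Suppose first that $|u-F|\le\delta'\le C\e^{1/2}$ in $Q_R(X)$, for a front $F$ and $100\ell\le R\le\rho$. We claim that some front $\hat F$ satisfies
\begin{equation}\label{flatstep}
|u-\hat F|\le C(\ell/R)^2\delta'+CR^2\e^{0.9}\quad\text{in }Q_\ell(X).
\end{equation}
Apply Lemma \ref{frontlem} to $u-F$. If the line of $F$ misses $B_{R/16}(x)$, then $hF'=O(e^{-c\ell})$ in $Q_\ell(X)$, and we take $\hat F=F$. Otherwise $|h_t-h_{ss}|\le C\e^{0.9}$ in the backward cylinder of radius $R/10$ around the projection of $X$. On the cylinder of radius $\ell$, $h$ therefore differs from an affine function $h_0(s)=O(\e^{1/2})$ by at most the right side of \eqref{flatstep}. There $F+h_0F'$ is within $C\e$ of a rigidly moved front, and the claim follows.

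It remains to treat a triod, with vertex $p$ at distance $d$ from $x$. In $B_{0.8d}(x)$ the triod agrees with a flat cone, so $U$ is within $Ce^{-cd}$ of a front in $B_{d/2}(x)$. If $d\ge\rho/10$, use \eqref{flatstep} with $R=\rho/20$. If $d<\rho/10$, apply Theorem \ref{flat} in $Q_{\rho/2}(t,p)$, with $r=2\max(d,200\ell)$. By \eqref{norm}, the rigid mode obtained has $|a|+|\omega|r\le C\e^{1/2}$. Hence $U+\xi$ is within $C\e$ in $B_r(p)$ of a rigidly moved wave $\hat U$, and
$$
|u-\hat U|\le C(r/\rho)^\mu\delta_1+C\rho^2\e^{0.9}\quad\text{in }Q_r(t,p).
$$
This suffices if $d\le200\ell$. Otherwise, replace $\hat U$ by a front in $B_{d/2}(x)$ and apply \eqref{flatstep} with $R=d/2$.
\end{proof}

\section{Generation of the network: Proof of Theorem \ref{gen}}\label{sec4}

Lemma \ref{kato} allows perturbations to grow like $e^t$, which is too fast over a time of order $|\log\e|$. Near a cone, the rate is in fact arbitrarily small.

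\begin{lem}\label{slow}
For $\lambda>0$ there is $C_\lambda$ such that, for every cone $\C$ and every solution $\bar u$ of \eqref{P}, with $\beta=\|\bar u(1)-v^\C(1)\|$,
$$
\|\bar u(t)-v^\C(t)\|\le C_\lambda e^{\lambda t}\beta
$$
for all $t\ge1$ for which the right side is at most $1/C_\lambda$.
\end{lem}

\begin{proof}
Otherwise, for each $k$, there are a difference $\phi^k=\bar u^k-v^{\C_k}$ and a first time $t_k$ at which $\|\phi^k(t_k)\|=ke^{\lambda t_k}\beta_k\le1/k$. By Lemma \ref{kato}, $\beta_k>0$ and $t_k\to\infty$. Choose $x_k$ with $|\phi^k(t_k,x_k)|\ge\frac12\|\phi^k(t_k)\|$. The functions $\phi^k(t_k+t,x_k+x)/\|\phi^k(t_k)\|$ are bounded by $e^{\lambda t}$ for $1-t_k\le t\le0$. They solve \eqref{lin} with $g=0$ and with coefficients which, by Theorem \ref{waves}, converge along a subsequence to a standing wave. A limit is a nonzero bounded ancient solution which tends to $0$ as $t\to-\infty$. This contradicts Corollary \ref{ancient}.
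\end{proof}

Now let $\C=\C(x_0)$. Let $\bar u$ be the solution whose initial value is $u(0)$ in $B_{4\ell}(x_0)$ and $v^\C(0)$ outside. The initial values of $\bar u$ and $v^\C$ differ only in at most three strips of width $C\e\ell^2$, so $\beta\le C\e\ell^2$ by Lemma \ref{kato}. With $c$ from Theorem \ref{waves}(1), take $C_1=1/c$ and $\lambda=c/100$. For $t_1-1\le t\le t_1$, we obtain
$$
\|\bar u(t)-U^\C\|\le C\e^{0.99}\ell^2+C\e.
$$
Finally, Lemma \ref{kato} gives $|u-\bar u|\le Ce^{t-\ell^2/t}$ in $B_{2\ell}(x_0)$, which is at most $\e$ for $t\le t_1$. \qed

\section{Propagation of the network: Proof of Theorem \ref{prop}}\label{sec5}

To avoid an initial layer, we freeze the solution before $t_1$: in this section $u(t)$ stands for $u(\max(t,t_1))$, $t\in\R$, and likewise $Z(t)$. Then $u$ solves \eqref{P} with an additional source $G$ which vanishes for $t>t_1$. By Theorem \ref{gen} and interior estimates, $G$ and each of its spatial derivatives are $O(\e^{0.95})$.

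Set
$$
\alpha=\tfrac34,\qquad\delta=\e^{\alpha+1/1000},\qquad A(r)=(\e r)^\alpha.
$$
Let $K\ge1$ be a H\"older constant of exponent $\alpha$, for the parabolic distance, of the unit tangent on each evolving arc of $\Gamma$. We write $\tg$ for the unit tangent of $Z$. For $t_1\le T'\le T\e^{-2}$, consider the following conditions at times up to $T'$.
\begin{itemize}
\item[(B1)] For every $X$ there is a standing wave $U$ with $|u-U|\le\delta$ in $Q_\ell(X)$.
\item[(B2)] If $X,Y$ lie on the same evolving arc of $Z$ and $|X-Y|\ge1$, then $|\tg(X)-\tg(Y)|\le4KA(|X-Y|)$.
\item[(B3)] $\dist_{C^1}(\e Z(t),\Gamma(\e^2t))\le\eta$ for $t\ge t_1$.
\end{itemize}
The small constant $\eta$ is fixed below. The last two conditions make sense because of the next lemma.

\subsection{Geometry and motion of the network}

\begin{lem}\label{geom}
Assume (B1). Then $Z(t)$, $t\le T'$, is a continuously moving network with smooth arcs. In $Q_{\ell/2}(X)$ it differs by $O(\delta)$, in position and direction, from the boundary of the cone in (B1), and has the same labels. Its curvature, its velocity and the rate of rotation of its tangents are $O(\delta)$. At points whose distance from the junctions is at least $\ell$,
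\begin{equation}\label{law}
|V-\kappa|\le C\delta^2+C\e^{0.9}\,1_{\{t\le t_1+\ell^2\}}.
\end{equation}
\end{lem}

\begin{proof}
By Theorem \ref{waves}(3) and compactness, every standing wave satisfies
$$
U_i-U_j\ge c\min\{1,\dist(\cdot,\Sigma_j)\}\ \text{ in }\Sigma_i,\qquad
|\nabla(U_i-U_j)|\ge c\ \text{ on }\partial\Sigma_i\cap\partial\Sigma_j,
$$
for $j\ne i$. At a vertex, the gradients of two such differences are normal to different lines. By interior estimates, the spatial derivatives of $u-U$, and their first time derivatives, are $O(\delta)$ in $Q_{\ell-1}(X)$. The implicit function theorem now gives all assertions except \eqref{law}. In particular, $Z(t)$ stays compact, since $Z(t_1)$ is compact and the velocity is bounded.

If $X\in Z$ is at distance at least $\ell$ from the junctions, we may replace $U$ in $Q_{\ell/5}(X)$ by a front $F$, with labels $1,2$ say, at a cost $O(e^{-c\ell})$. Apply Lemma \ref{frontlem} to $u-F$, and let $E$ denote the right side of \eqref{law}. We get $|h|_2\le C\delta$ and $|h_t-h_{ss}|\le CE$ near $X$. Also, $u_1-u_2$ differs from $(F_1-F_2)(z+h)$ by $O(E)$ in the norm $|\cdot|_2$. Its zero set is therefore a graph $z=q(t,s)$ with $|q+h|_2\le CE$, and \eqref{law} follows.
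\end{proof}

Theorem \ref{gen} gives (B1) for $T'=t_1$, even with $\e^{0.95}$ in place of $\delta$. The argument above then shows that $Z(t_1)$ differs from $\e^{-1}\Gamma(0)$ by $O(\e^{0.95})$ in position and direction. Hence (B2) and (B3) also hold for $T'=t_1$.

We shall use \eqref{law} in an integrated form. Suppose that an arc is a graph $z=q(t,s)$, with $|q_s|\le1$, over an interval of length $r\ge\ell^2$ and during a time at most $r^2$, and that this piece stays at distance at least $\ell$ from the junctions. If $\chi(t,s)$ vanishes at the ends of the interval and $|\chi|+r|\chi_s|\le1$, then
\begin{equation}\label{weak}
\begin{split}
\Big|\iint\chi\,(q_t-\partial_s\arctan q_s)\,ds\,dt\Big|
&\le C(\e r^3+\e^{0.9}r^2)\\
&\le C\big\{(\e r)^{1/4}+\e^{0.15}\big\}A(r)r^2.
\end{split}
\end{equation}
For times $t>t_1$ this follows from \eqref{law}. For $t<t_1$, we have $q_t=0$, and $\arctan q_s$ is within $\e^{0.9}$ of a $C\e$-Lipschitz function; we integrate the difference by parts.

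Let $r_0$ be small, depending on the flow and on $K$, and let $\eta$ be small compared with $r_0$. Under (B3), in any cylinder of radius $100r_0/\e$, each arc of $Z$ is a single graph of small slope over a fixed direction, and two arcs can both meet the cylinder only if they leave a common junction nearby.

\begin{lem}\label{height}
Assume (B1)--(B3), and let $\ell^2\le r\le r_0/\e$. During a time $r^2$, each junction moves by at most $CA(r)r$. For every $X$, there is a cone such that, in $Q_r(X)$, the set $Z$ lies within $CA(r)r$ of the boundary of the cone, and their labels agree outside this neighborhood.
\end{lem}

\begin{proof}
Write an arc as a graph over its tangent line at one point. Within parabolic distance $Cr$ of that point, $|q_s|\le CA(r)$ by (B2) and Lemma \ref{geom}. Use \eqref{weak} with $\chi=\chi(s)\ge0$, $\int\chi\,ds\ge cr$. The weighted mean of $q$ changes by at most $CA(r)r$ during a time $r^2$. By the slope bound, so does $q$.

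For a junction $p$, apply this to its three arcs, on the intervals at distance between $2r$ and $3r$ from $p(t)$. This is legitimate as long as the junction and the arcs have moved by less than $r/2$. It bounds the components of $p(t')-p(t)$ along the three normals, and hence $|p(t')-p(t)|$, by $CA(r)r$. Since $CA(r)\le Cr_0^\alpha<1/4$, the restriction is removed by continuity.

If a junction is within $10r$ of $x$ at time $t$, take the triod at that junction whose rays are within $C\delta$ of the tangents. Otherwise at most one arc meets $Q_r(X)$. Take its tangent line at a point of $Q_r(X)$, or a trivial cone if there is no such point.
\end{proof}

\subsection{Improvement of the three conditions}

\begin{prop}\label{boot}
For small $\e$, if (B1)--(B3) hold up to $T'$, then they hold up to $T'$ with $\delta/2$, $2K$, $\eta/2$ in place of $\delta$, $4K$, $\eta$. Moreover, the distance in (B3) tends to $0$ as $\e\downarrow0$, uniformly in $t$ and $T'$.
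\end{prop}

\begin{proof}
We argue along an arbitrary sequence $\e\downarrow0$ with $\e^2T'\to T_*\in[0,T]$.

\medskip\noindent{\it Step 1: the limit flow.}
By (B2) and Lemmas \ref{geom} and \ref{height}, a subsequence of the networks $\e Z(\e^{-2}t)$ converges in $C^1$, uniformly in time, to networks $\Gamma_*(t)$, $0\le t\le T_*$, with $\Gamma_*(0)=\Gamma(0)$. Their angles are $120^\circ$, their tangents are $\alpha$-H\"older for the parabolic distance, and their junctions are $\frac{1+\alpha}2$-H\"older in time. As $\delta^2=o(\e)$, \eqref{law} shows that the arcs solve $q_t=\partial_s\arctan q_s$ for $t>0$. They are thus smooth away from the junctions, and interior Schauder estimates give
\begin{equation}\label{curv}
|\kappa|\le C\min(d,\sqrt t\,)^{\alpha-1},
\end{equation}
where $d$ is the distance to the junctions. In particular $\kappa$ is square integrable on the evolving network, because $\alpha>1/2$.

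We use the weak-strong uniqueness theorem of Fischer, Hensel, Laux and Simon \cite[Theorem 1]{FHLS}: a BV solution of planar multiphase curvature flow coincides, for almost every time, with a smooth network flow having the same initial value, as long as the latter exists. With equal surface tensions, a BV solution is an evolving partition of bounded perimeter, having a square integrable distributional normal velocity $V$, such that
\begin{gather}
\int\!\!\int_{\Gamma_*(t)}\big(V\nu\cdot B+\operatorname{div}_{\Gamma_*}B\big)\,d\mathcal H^1dt=0
\quad\text{for all test fields }B,\label{bv1}\\
\mathcal H^1(\Gamma_*(t))+\int_0^t\!\!\int_{\Gamma_*(t')}V^2\,d\mathcal H^1dt'\le\mathcal H^1(\Gamma_*(0))
\quad\text{for a.e. }t.\label{bv2}
\end{gather}
In our case the distributional velocity is $\kappa$, since the paths of the junctions have zero $\mathcal H^2$ measure in space-time. Identity \eqref{bv1} follows by integration by parts, as the three tangents at a junction sum to zero.

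To check \eqref{bv2}, mollify the path $p$ of each junction on the time scale $r^2$. The result satisfies $|p_r-p|\le Cr^{1+\alpha}$ and $|\dot p_r|\le Cr^{\alpha-1}$. Let $\zeta$ be a fixed smooth function of $|x-p_r(t)|/r$ near each junction, equal to $0$ in $B_r(p_r)$ and to $1$ outside the discs $B_{2r}(p_r)$. For $t\ge r^2$,
$$
\frac d{dt}\int_{\Gamma_*}\zeta=\int_{\Gamma_*}\big(-\zeta\kappa^2+\kappa\,\nu\cdot\nabla\zeta-\dot p_r\cdot\nabla\zeta\big).
$$
On the support of $\nabla\zeta$, both $\kappa$ and $\nu\cdot\nabla\zeta$ are $O(r^{\alpha-1})$. The integral of $\nabla\zeta$ near a junction is $O(r^\alpha)$, by the angle condition. So the last two terms contribute $O(r^{2\alpha-1})$. Letting $r\downarrow0$ gives \eqref{bv2}.

Therefore $\Gamma_*=\Gamma$ on $[0,T_*]$, and the distance in (B3) tends to $0$.

\medskip\noindent{\it Step 2: the tangents.}
Suppose that $|\tg(X)-\tg(Y)|>2KA(r)$, where $r=|X-Y|\ge1$ and $X=(t,x)$ is the later point. By Step 1 and the choice of $K$, $\e r\to0$. Also $r\ge\ell^3$, since otherwise Lemma \ref{geom} gives $|\tg(X)-\tg(Y)|\le C\delta\ell^6=o(\e^\alpha)$. Write $A=A(r)$, so that $A\to0$ and $\delta=o(A)$.

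Assume first that the distance from $x$ to the junctions of $Z(t)$, divided by $r$, tends to infinity. Write the arc as a graph $q$ over its tangent line at $X$, and put
$$
H^\e(\tau,\sigma)=\frac{q(t+r^2\tau,r\sigma)}{Ar}.
$$
By (B2) and Lemma \ref{height}, along a subsequence, $H^\e$ and $H^\e_\sigma$ converge locally uniformly on $(-\infty,0]\times\R$. The limit $H$ solves the heat equation by \eqref{weak}, and $H_\sigma$ is globally $\alpha$-H\"older. An ancient solution of the heat equation with sublinear growth is constant, so $H_\sigma$ is constant.

Otherwise, along a subsequence, a junction $p(t)$ is within $O(r)$ of $x$. Write its three arcs as graphs over three rays from $p(t)$ at exactly $120^\circ$, within $C\delta$ of the tangents. Orient their normals $\nu_m$ counterclockwise, so that $\nu_1+\nu_2+\nu_3=0$. The same scaling gives solutions $H_1,H_2,H_3$ of the heat equation in $\{\sigma>0\}$, with globally H\"older derivatives $\partial_\sigma H_m$, and the convergence holds up to the junction. At time $t'$, the heights of the junction are $\nu_m\cdot(p(t')-p(t))$, and the three slopes there agree up to $O(\delta)$. In the rescaled variables the junction lies at $\sigma=O(A)$. Hence
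\begin{equation}\label{bc}
H_1+H_2+H_3=0,\qquad\partial_\sigma H_1=\partial_\sigma H_2=\partial_\sigma H_3\qquad\text{at }\sigma=0.
\end{equation}
Extend the sum oddly and the differences evenly in $\sigma$. The same Liouville theorem shows that each $\partial_\sigma H_m$ is constant.

In both cases $|\tg(X)-\tg(Y)|=o(A)$, which is a contradiction.

\medskip\noindent{\it Step 3: the profile.}
Fix $X$, and let $\C$ be the cone given by Lemma \ref{height} for $r=2\rho$, where $\rho=\e^{-1/100}$. Put $\delta_1=\e^\alpha\rho^{1+\alpha}\ge\delta$. We claim that
\begin{equation}\label{glue}
|u-U^\C|\le C\delta_1\quad\text{in }Q_\rho(X).
\end{equation}
Let $Y=(t',y)\in Q_\rho(X)$, and let $\C'$ be the cone given by (B1) at $Y$. In $B_{\ell/2}(y)$, the two cones agree outside a $C\delta_1$-neighborhood of their boundaries. If $\C$ is a triod with vertex in $B_{\ell/4}(y)$, then $\C'$ is its image under a rigid motion which moves $y$ by $O(\delta_1)$. If not, each cone agrees in $B_{\ell/6}(y)$ with a flat or trivial cone. These either differ by such a rigid motion or agree in $B_{\ell/12}(y)$. In all cases, Theorem \ref{waves}(2) gives $|U^\C(y)-U^{\C'}(y)|\le C\delta_1+Ce^{-c\ell}$, which proves \eqref{glue}.

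Since $C\delta_1\le\e^{1/2}$ and $\mu-1-\alpha=1/8$, Proposition \ref{improve} provides a standing wave whose distance from $u$ in $Q_\ell(X)$ is at most
$$
C\ell^2\e^{\alpha+1/800}+C\e^{0.88}\le\delta/2.
$$
This finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{prop}}

The set of $T'\in[t_1,T\e^{-2}]$ for which (B1)--(B3) hold is a closed interval containing $t_1$. It is also relatively open. Indeed, the improved form of (B1) in Proposition \ref{boot} implies (B1) for a short further time, since $\partial_tu$ is bounded. Then (B2) and (B3) persist by the bounds on velocities in Lemma \ref{geom}. So the conditions hold up to $T\e^{-2}$, and Proposition \ref{boot} gives the convergence of the networks.

If $\dist(x,Z(t))\ge\ell$, the cone in (B1) agrees in $B_{\ell/4}(x)$ with the trivial cone of the dominant species. By Theorem \ref{waves}(2), $u(t,x)$ is within $\delta+Ce^{-c\ell}\le\e^{3/4}$ of the corresponding unit vector. \qed

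\section{Standing waves: Proof of Theorem \ref{waves}}\label{sec6}

From now on $b$ is large, and constants do not depend on $b$.

\subsection{Segregated states}

On each sector $\Sigma$ of a cone $\C$, let $W$ be the decreasing limit, as $t\uparrow\infty$, of the solution of
\begin{equation}\label{kpp}
\partial_ty=\Delta y+y(1-y)\ \text{ in }\Sigma,\qquad y=0\ \text{ on }\partial\Sigma,\qquad y(0)=1.
\end{equation}
Put $\mathbf W^\C=(W1_{\Sigma_i})_{i=1}^n$, and let $d(x)$ be the distance to the boundary of the cone. Comparison with the positive stationary solutions in large discs shows that $W\to1$ as $d\to\infty$. A Harnack chain then gives
\begin{equation}\label{lower}
c\min(d,1)^M\le W\le1
\end{equation}
for some $M\ge1$. If the vertex is $0$ and $a\in\overline\Sigma$, then $\Sigma+a\subset\Sigma$, so comparison gives
\begin{equation}\label{mono}
a\cdot\nabla W\ge0\quad\text{in }\Sigma.
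\end{equation}
The translates of $W$ along a boundary ray thus increase to a positive bounded solution depending on one variable, and there is only one such solution. It follows that $\mathbf W^{\C_k}\to\mathbf W^\C$ locally uniformly whenever $\C_k\to\C$ locally.

There is a barrier $\Theta$ satisfying, in each sector and in the weak sense,
\begin{equation}\label{theta}
1\le\Theta\le C,\qquad(\Delta+1-2W)\Theta\le-c\Theta.
\end{equation}
For a trivial cone take $\Theta=1$. Otherwise $d$ is concave in each sector, and $\Theta_0=W+\beta(2-e^{-3d})$ satisfies
$$
(\Delta+1-2W)\Theta_0\le-W^2+\beta(2-10e^{-3d}).
$$
For small $\beta>0$ the right side is at most $-\beta$; use \eqref{lower} where $d\ge1/3$. We take $\Theta=\Theta_0/\beta$.

\begin{lem}\label{seg}
There is $\gamma\in(0,1/32)$ such that, for large $b$, every solution of \eqref{P} on $(0,\infty)\times\R^2$ satisfies $\min(u_i,u_j)\le b^{-2\gamma}$ for $i\ne j$ and $t\ge b^{-1/4}$.
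\end{lem}

\begin{proof}
Fix $X$, and let $M_i(r)=\sup_{Q_r(X)}u_i$, where $b^{-1/4}\le r\le b^{-1/8}$. Testing the equations of $u_i$ and $u_j$ with a cut-off gives
$$
b\iint_{Q_{r/2}(X)}u_iu_j\le Cr^2\min(M_i(r),M_j(r)).
$$
If $\max(M_i,M_j)\le b^{-1/4}$, we are done. Otherwise, the set where both $u_i>M_i/2$ and $u_j>M_j/2$ occupies a fraction at most $Cb^{-1/4}$ of $Q_{r/2}(X)$. So one of the two, say $u_i$, is at most $M_i/2$ on a third of this cylinder. Since $(\partial_t-\Delta)u_i\le M_i$, the weak Harnack inequality gives $M_i(r/8)\le(1-c+r^2)M_i(r)$. Thus $M_iM_j$ decreases by a fixed factor from $r$ to $r/8$. The number of available steps is proportional to $\log b$, and the lemma follows.
\end{proof}

Call a solution of \eqref{P} \emph{$\C$-admissible} in a region if it is within $b^{-\gamma}$ of $\mathbf W^\C$ there.

\begin{lem}\label{close}
For large $b$, $v^\C$ is $\C$-admissible for $t\ge C\log b$.
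\end{lem}

\begin{proof}
Let the labels be $1,2,3$; for a flat cone put $v_3=0$. For two labels,
\begin{equation}\label{diff}
(\partial_t-\Delta)(v_i-v_j)=(v_i-v_j)\Big(1-v_i-v_j-b\sum_{l\ne i,j}v_l\Big).
\end{equation}
By symmetry $v_i-v_j$ vanishes on the line separating $\Sigma_i$ from $\Sigma_j$, so it is nonnegative on the side of $\Sigma_i$. Put $\beta=b^{-2\gamma}$ and $t_0=b^{-1/4}$. For $t\ge t_0$, Lemma \ref{seg} gives $v_2,v_3\le\beta$ in $\Sigma_1$ and $v_1\le\beta$ on $\partial\Sigma_1$.

The function $v_1$ is a sub solution of the equation in \eqref{kpp}. By \eqref{theta}, $W+(\beta+e^{-c(t-t_0)})\Theta$ is a super solution, and so it bounds $v_1$ in $\Sigma_1$.

For a lower bound, let $\hat v=v_1-v_2-v_3$. Then
$$
(\partial_t-\Delta)\hat v=\hat v(1-v_1-v_2-v_3)+2(b-1)v_2v_3.
$$
The right side is always at least $-C$. Hence $\hat v(t_0)\ge1-Cb^{-1/4}$ at points of $\Sigma_1$ where $d\ge b^{-1/16}$. For $t\ge t_0$, the right side is at least $\hat v(1-\hat v)-4\beta$ in $\Sigma_1$, and $\hat v\ge-\beta$ on $\partial\Sigma_1$. Estimating $(W-\hat v)_+$ with the heat kernel, we find $\hat v(1)\ge W-C(\beta+b^{-1/16})\ge W-C\beta$. For a large constant $C'$, \eqref{theta} shows that $y=W-C'\beta\Theta$ satisfies $-\Delta y\le y(1-y)-4\beta$. Therefore $v_1\ge\hat v\ge y$ for $t\ge1$.

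Altogether, $\|v(t)-\mathbf W^\C\|\le C\beta+Ce^{-ct}$ for $t\ge1$.
\end{proof}

\subsection{The linearized equation for large competition}

\begin{lem}\label{absent}
There is $\gamma'>0$ with the following property. In $Q_r(X)$, let $w$ be the mean of a $\C$-admissible and a $\C'$-admissible solution, and let $\phi$ solve \eqref{lin}. If neither cone has a sector labelled $l$ meeting $B_r(x)$, then in $Q_{r/2}(X)$
$$
w_l\le Ce^{-crb^{\gamma'}},\qquad|\phi_l|\le Cbe^{-crb^{\gamma'}}\|\phi\|+C\|g\|.
$$
\end{lem}

\begin{proof}
Let $\gamma'=\gamma/(2M)$ and $r_1=10b^{-\gamma'}$, and let $u$ be one of the two solutions. By \eqref{lower}, every disc of radius $r_1/2$ in $B_r(x)$ contains a disc of radius $r_1/10$ on which $\sum_{j\ne l}u_j\ge b^{-\gamma}$. Suppose that $y\ge0$ satisfies
$$
(\partial_t-\Delta)y\le\Big(1-\frac b2\sum_{j\ne l}u_j\Big)y+G.
$$
Since $b^{1-\gamma}r_1^2\to\infty$, the Feynman-Kac formula gives $y(Y)\le(1-c)\sup_{Q_{r_1}(Y)}y+C\|G\|$. We iterate this a number of times proportional to $r/r_1$. Taking $y=u_l$ and $G=0$ proves the first bound, in $Q_{3r/4}(X)$. Then, by \eqref{katoi}, we may take $y=|\phi_l|$ and $G=bw_l|\phi|+|g|$.
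\end{proof}

Let $D_{ij}$ be the interior of $\overline{\Sigma_i\cup\Sigma_j}$. A \emph{Jacobi field} of a cone is a locally bounded function $\Phi=(\Phi_i)$ of $(t,x)$, with $\Phi_i=0$ outside $\Sigma_i$, such that for $i\ne j$ the difference $\Phi_i-\Phi_j$ solves
\begin{equation}\label{jac}
\partial_ty=\Delta y+(1-2W)y
\end{equation}
in $D_{ij}$. If a bounded Jacobi field vanishes on the boundaries of the sectors, then \eqref{theta} gives
\begin{equation}\label{decay}
\|\Phi(t)\|\le Ce^{-c(t-t')}\|\Phi(t')\|,\qquad t>t'.
\end{equation}

\begin{lem}\label{compact}
Let $b_k\to\infty$. On domains exhausting $(t_-,t_+]\times\R^2$, let $w^k$ be the mean of a $\C_k$-admissible and a $\C_k'$-admissible solution, where both cones converge locally to $\C$. Let $\phi^k$ be locally uniformly bounded solutions of \eqref{lin}, with $b_kg^k\to0$ locally uniformly. Then a subsequence converges, locally uniformly in the open sectors, to a Jacobi field $\Phi$ of $\C$, and
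\begin{equation}\label{noconc}
\limsup_k\|\phi^k\|_{Q_1(X)}\le C\|\Phi\|_{Q_2(X)}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{absent}, $b_kw_l^k$ and $b_k\phi_l^k$ tend to $0$ locally uniformly outside $\overline{\Sigma_l}$. Omitting $k$, we have
\begin{align*}
(\partial_t-\Delta)(\phi_i-\phi_j)={}&(1-2w_i)\phi_i-(1-2w_j)\phi_j+g_i-g_j\\
&-b\sum_{l\ne i,j}\big\{w_l(\phi_i-\phi_j)+(w_i-w_j)\phi_l\big\}.
\end{align*}
Locally in $D_{ij}$, the right side is bounded and its last line tends to $0$. So a subsequence of $\phi_i^k-\phi_j^k$ converges locally uniformly there. The limit solves \eqref{jac}, since $w^k\to\mathbf W^\C$. Finally, by Lemma \ref{kato} and the mean value inequality,
$$
\|\phi^k\|_{Q_1(X)}\le C\iint_{Q_2(X)}|\phi^k|+C\|g^k\|_{Q_2(X)},
$$
and \eqref{noconc} follows by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{waves}}

(1) Let $\phi=\partial_tv^\C$. We claim that there is $T_0$ such that $\|\phi(t+T_0)\|\le\frac12\|\phi(t)\|$ for large $b$ and $t\ge C\log b$. Fix $T_0>5$, and suppose that this fails along $b_k\to\infty$. After translation and normalization, $\|\phi^k(0)\|=1$ and $|\phi^k(T_0,0)|>1/2$. Lemma \ref{kato} gives $|\phi^k|\le e^t$. By Lemmas \ref{close} and \ref{compact}, a subsequence converges to a Jacobi field of some cone. This field vanishes on the boundaries of the sectors, since $\phi_i^k=\phi_j^k$ there by symmetry. Now \eqref{decay} and \eqref{noconc} give $1/2\le Ce^{-cT_0}$, which is false for large $T_0$. The claim follows, and with it the exponential convergence. The limit $U^\C$ is $\C$-admissible and has the symmetries of $\C$.

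(2) Since $-\Delta U_i\le1$ and $0\le U_i\le1$, Caccioppoli's inequality bounds $\nabla U$ in $L^2$ on unit discs. Lemma \ref{kato}, applied to the derivatives of $U$, turns this into a uniform bound.

Let $N(r)$ be the supremum of $|U^\C(x)-U^{\C'}(x)|$ over all $x$ and all pairs of cones agreeing in $B_r(x)$. It suffices to find $L$ such that $N(r)\le\frac12N(r-L)$ for $r\ge L$ and large $b$. If there is none, we obtain $b_k,L_k\to\infty$, distinct cones agreeing in $B_{L_k}(0)$, and normalized differences $\phi^k$ with $|\phi^k|\le1$ in $B_{L_k}(0)$ and $|\phi^k(0)|>1/2$. Along a subsequence, the cones converge to a flat or trivial cone. In the flat case, reflection in the common line, combined with the exchange of its two labels, is a symmetry of both cones. So in either case the limit Jacobi field is bounded and stationary, and it vanishes on the boundaries of the sectors. It is zero by \eqref{decay}, in contradiction with \eqref{noconc}.

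(3) Species which are absent initially remain absent. The other assertions on signs follow from \eqref{diff}, the strong maximum principle and Hopf's lemma; the functions concerned are not identically zero because $U^\C$ is admissible. For a flat cone, the system for $(v_i,-v_j)$ is cooperative, so the monotonicity of the initial value is preserved. It is strict in the limit, by the strong maximum principle. \qed

\section{A `flatness' principle: Proof of Theorem \ref{flat}}\label{sec7}

Number the three rays of the triod by $m=1,2,3$. Let $\nu_m$ be their counterclockwise unit normals. Near ray $m$, we use the coordinate $s$ along the ray and $z=x\cdot\nu_m$. Let $W_0(z)$ be the odd extension of the solution $W$ of the half-line.

We record two consequences of Section \ref{sec6}. Letting $b\uparrow\infty$ in Theorem \ref{waves}(2) and using elliptic estimates, we find, for the labels $i$ on $\{z>0\}$ and $j$ on $\{z<0\}$,
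\begin{equation}\label{Wexp}
\mathbf W_i-\mathbf W_j=W_0(z)+O(e^{-cs})\quad\text{in $C^1$ on }\{|z|\le s,\ s\ge1\}.
\end{equation}
Also, by \eqref{diff} and Lemma \ref{absent}, $U_i-U_j$ converges to $\mathbf W_i-\mathbf W_j$ in $C^1_{\rm loc}(D_{ij})$ as $b\uparrow\infty$, along any locally convergent sequence of cones.

\subsection{A Liouville theorem for Jacobi fields}

\begin{lem}\label{liou}
Let $\Phi$ be a Jacobi field on $(-\infty,0]\times\R^2$.
\begin{enumerate}
\item If the cone is trivial and $\Phi$ is bounded, then $\Phi=0$. If it is flat and $\Phi$ is bounded, then $\Phi_i-\Phi_j$ is a constant multiple of $W_0'(z)$.
\item If the cone is a triod with vertex $0$ and $|\Phi|\le C(1+|x|+|t|^{1/2})^\mu$, then $\Phi=(a+\omega x^\perp)\cdot\nabla\mathbf W$ for some $a,\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
The trivial case follows from \eqref{decay}. For a triod, take polar coordinates in which one sector is $\{|\theta|<\pi/3\}$, and give alternating signs to the components of $\Phi$ on consecutive sectors. This identifies $\Phi$ with a scalar solution of \eqref{jac} on the double cover of $\R^2\setminus\{0\}$, which changes sign under $\theta\mapsto\theta+2\pi$. In the same way, $\mathbf W$ becomes a solution $\tilde W$ of $-\Delta\tilde W=\tilde W(1-|\tilde W|)$, even in $\theta$ and positive for $|\theta|<\pi/3$. The product of two such sign-changing functions is a function on the plane.

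By mollifying in time, we may assume that all time derivatives of $\Phi$ are Jacobi fields with the same growth. Caccioppoli's inequality with logarithmic cut-offs shows that their gradients are square integrable near $0$, and that the vertex contributes nothing to integrations by parts.

\medskip\noindent{\it Step 1: positivity.}
Let $\mathcal E(y)=\int\{|\nabla y|^2-(1-2W)y^2\}\,dx$. By \eqref{mono}, $\partial_1\tilde W\ge0$ for $|\theta|<\pi$, and $-\partial_2\tilde W\ge0$ for $\pi/3<\theta<\pi$. The second inequality also holds for $0<\theta<\pi/3$. Indeed, for $\lambda>0$, reflection in $\{x_2=\lambda\}$ maps the part of the first sector above this line into the sector, and we may compare the solution of \eqref{kpp} with its reflection. By symmetry and the strong maximum principle,
$$
\partial_1\tilde W>0\ \text{ for }|\theta|<\pi,\qquad-\partial_2\tilde W>0\ \text{ for }0<\theta<2\pi.
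$$
Both functions solve \eqref{jac}. Split a sign-changing function into its even and odd parts in $\theta$, which are orthogonal for $\mathcal E$. The even part vanishes at $\theta=\pm\pi$, and the odd part at $\theta=0,2\pi$. Thus each satisfies the Dirichlet condition on a slit plane carrying a positive stationary solution $J$. For a compactly supported $y$ of either parity, the ground state representation gives
\begin{equation}\label{ground}
\mathcal E(y)\ge\int J^2|\nabla(y/J)|^2dx\ge0.
\end{equation}
For a flat cone, \eqref{ground} holds in the plane with $J=W_0'$.

\medskip\noindent{\it Step 2: $\Phi$ is stationary} (cf.\ \cite{CM}).
For a space-time cut-off $\zeta$ vanishing at early times, the equation gives
\begin{equation}\label{cacc}
\int_{-\infty}^0\mathcal E(\zeta\Phi)\,dt\le\iint\big(|\nabla\zeta|^2+|\zeta\zeta_t|\big)\Phi^2.
\end{equation}
Let $\zeta$ be a cut-off between $Q_R$ and $Q_{2R}$, and $\zeta_1$ one between $Q_{2R}$ and $Q_{4R}$. We use the Cauchy-Schwarz inequality for $\mathcal E\ge0$, and then \eqref{cacc} for $\zeta_1\Phi$ and for $\zeta^2\Phi_t$:
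$$
\iint\zeta^2\Phi_t^2=-\int\mathcal E(\zeta_1\Phi,\zeta^2\Phi_t)\,dt
\le\frac C{R^2}\Big(\iint_{Q_{4R}}\Phi^2\Big)^{1/2}\Big(\iint\zeta^2\Phi_t^2\Big)^{1/2}.
$$
Hence $\iint_{Q_R}\Phi_t^2\le CR^{-4}\iint_{Q_{4R}}\Phi^2$. Applying this twice and letting $R\uparrow\infty$ gives $\Phi_{tt}=0$, because $\mu<2$. The growth in $t$ is sublinear, so $\Phi_t=0$.

\medskip\noindent{\it Step 3: bounded fields} (cf.\ \cite{BCN}).
If $\Phi$ is bounded and stationary, then $\mathcal E(\zeta\Phi)=\int|\nabla\zeta|^2\Phi^2$, which tends to $0$ along logarithmic cut-offs at infinity. By \eqref{ground}, each parity part of $\Phi$ is a multiple of the corresponding $J$. This proves (1), and also (2) for bounded fields.

\medskip\noindent{\it Step 4: growing fields.}
Since $1-2W\le-1/2$ where $d$ is large, a stationary field of polynomial growth decays exponentially in $d$, up to a polynomial factor in $|x|$. So does its gradient. Let $\chi$ be a cut-off equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$, and put
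$$
h_m(s)=\int\chi(z/s)\,(\Phi_i-\Phi_j)\,W_0'(z)\,dz.
$$
By \eqref{Wexp}, $h_m''=O(e^{-cs})$. Thus $h_m'$ has a limit $\omega_m$, and $h_m-\omega_ms$ is bounded. Apply Green's formula to $\Phi$ and $a\cdot\nabla\tilde W$ on large triangles with sides perpendicular to the rays. In the limit we get $\sum_m\omega_m\,a\cdot\nu_m=0$ for all $a$, so the three $\omega_m$ have a common value $\omega$. After subtracting $\omega x^\perp\cdot\nabla\mathbf W$, we may assume that every $h_m$ is bounded.

Then $\Phi$ is bounded. If not, let $x_\lambda$ maximize $e^{-\lambda|x|}|\Phi(x)|$. As $\lambda\downarrow0$, both $|\Phi(x_\lambda)|$ and $|x_\lambda|$ tend to infinity. The functions $\Phi(x_\lambda+x)/|\Phi(x_\lambda)|$ are bounded by $e^{\lambda|x|}$, and a subsequence converges to a nonzero bounded Jacobi field of a flat or trivial cone. In the flat case the limit is orthogonal to $W_0'$, because $h_m$ is bounded. This contradicts (1). Step 3 now completes the proof.
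\end{proof}

\subsection{The adjoint null vector}

The positive functions $\psi_1,\psi_2$ of Section \ref{fronts} solve
\begin{equation}\label{adj}
\begin{split}
\psi_1''+(1-2F_1)\psi_1&=bF_2(\psi_1-\psi_2),\\
\psi_2''+(1-2F_2)\psi_2&=bF_1(\psi_2-\psi_1).
\end{split}
\end{equation}

\begin{lem}\label{adjlem}
They can be normalized so that
$$
|\psi_1-\psi_2|\le C/b,\qquad\psi_i+|\psi_i'|\le Ce^{-c|z|},
$$
and so that both converge uniformly to $W_0'/\int(W_0')^2dz$ as $b\uparrow\infty$.
\end{lem}

\begin{proof}
Normalize first by $\max_i\|\psi_i\|=1$. The difference $y=\psi_1-\psi_2$ solves
$$
y''-(bS-1)y=2F_1\psi_1-2F_2\psi_2,
$$
and the right side is bounded in absolute value by $2S$. The maximum principle and \eqref{Sbound} give $|y|\le4/(b-1)$. By \eqref{adj}, the $\psi_i''$ are then uniformly bounded.

There is $z_0$, independent of $b$, such that $F_1\ge7/8$ and, by Lemma \ref{absent}, $bF_2\le1/8$ for $z\ge z_0$. On that half-line, $(1,2)$ and $(1,2)e^{-z/2}$ are strict super solutions of the cooperative system \eqref{adj}. This gives the decay of $\psi_i$ for $z>0$, and the case $z<0$ is symmetric. The decay of $\psi_i'$ follows by interpolation.

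Along subsequences, $\psi_1$ and $\psi_2$ converge in $C^1$ to a common limit $\psi\ge0$ with maximum $1$. It solves $\psi''+(1-2|W_0|)\psi=0$, by the first equation for $z>0$ and by the second for $z<0$. Hence $\psi=W_0'/\|W_0'\|$, and it remains to multiply by a constant.
\end{proof}

\subsection{Proof of Theorem \ref{flat}}

The upper bound in \eqref{norm} follows from Theorem \ref{waves}(2). On ray $m$,
$$
\xi_i-\xi_j=(a\cdot\nu_m+\omega s)\,\partial_z(U_i-U_j).
$$
For $s\ge1/2$ and large $b$, the last factor is at least $c$, by the $C^1$ convergence noted above and Hopf's lemma for $W$. Using $s\in[r/2,r]$ on the three rays gives the lower bound.

For the main estimate, we may assume $\|\phi\|_{Q_R}+bR^2\|g\|_{Q_R}\le1$. Define
$$
E(t,r)=\inf_\xi\|\phi-\xi\|_{Q_r(t,0)},\qquad R(t)=(R^2+t)^{1/2},
$$
and let $N$ be the supremum of $(R(t)/r)^\mu E(t,r)$ over $t\le0$ and $1\le r\le R(t)$. It is finite, and it suffices to bound it uniformly for large $b$.

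Suppose instead that there is a sequence with $b_k\to\infty$ and $N_k\to\infty$. Choose $(t_k,r_k)$ at which half of the supremum is exceeded, and let $R_k^*=R(t_k)$. Since $E\le1$, we have $R_k^*/r_k\to\infty$. Shift $t_k$ to $0$, divide by $E(t_k,r_k)$, and subtract the best rigid mode on $Q_{r_k}$. The resulting solutions $\phi^k$ satisfy
\begin{gather}
E(0,r_k)=\|\phi^k\|_{Q_{r_k}}=1,\qquad b_kr_k^2\|g^k\|\to0,\label{one}\\
E(t,r)\le C(r/r_k)^\mu\qquad\text{for }-\tfrac12(R_k^*)^2\le t\le0,\quad1\le r\le\tfrac12R_k^*.\notag
\end{gather}
Compare the best rigid modes at successive dyadic radii by means of \eqref{norm}. Since $\mu>1$, the resulting sums are dominated by their largest terms. We get
\begin{equation}\label{growth}
\|\phi^k\|_{Q_r}\le C(r/r_k)^\mu,\qquad r_k\le r\le\tfrac12R_k^*.
\end{equation}
Likewise, if $\xi^{k,t}$ is a best rigid mode on $Q_1(t,0)$, then
\begin{equation}\label{inner}
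\|\phi^k-\xi^{k,t}\|_{Q_r(t,0)}\le C(r/r_k)^\mu,\qquad1\le r\le\tfrac12R_k^*.
\end{equation}

\medskip\noindent{\it Case 1: $r_k$ is bounded.}
By \eqref{growth} and Lemmas \ref{compact} and \ref{liou}, a subsequence of $\phi^k$ converges to $(a+\omega x^\perp)\cdot\nabla\mathbf W$. The rigid modes $\xi^k$ with these parameters have the same limit. By \eqref{noconc}, $\phi^k-\xi^k\to0$ uniformly on $Q_{r_k}$, which contradicts \eqref{one}.

\medskip\noindent{\it Case 2: $r_k\to\infty$.}
Consider ray $m$, with labels $1,2$ say. With $\chi$ as in the proof of Lemma \ref{liou}, put
$$
h_m^k(t,s)=\int\chi(z/\sqrt{r_k})\,(\psi_1\phi_1^k-\psi_2\phi_2^k)\,dz,\qquad
H_m^k(\tau,\sigma)=h_m^k(r_k^2\tau,r_k\sigma).
$$
For $(\tau,\sigma)$ in a compact subset of $(-\infty,0]\times(0,\infty)$, we claim that
\begin{equation}\label{heat}
|(\partial_t-\partial_s^2)h_m^k|\le Ce^{-c\sqrt{r_k}}+Cb_k\|g^k\|.
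\end{equation}
Indeed, for $i=1,2$, the difference between $(L_U\phi)_i$ and the two-species operator at $F$ is
$$
-2(U_i-F_i)\phi_i-b\big\{(U_2-F_2)\phi_1+(U_1-F_1)\phi_2\big\}-b\sum_{l\ge3}(U_l\phi_i+U_i\phi_l).
$$
The middle term is the same for $i=1$ and $i=2$. It is therefore multiplied by $\psi_1-\psi_2=O(1/b)$, which removes the factor $b$. So the first two terms contribute $O(e^{-cr_k})$, by Theorem \ref{waves}(2). The last term is bounded by Lemma \ref{absent}. By \eqref{adj}, the two-species operator at $F$ gives $\partial_s^2h_m^k$ and terms containing derivatives of the cut-off, which are $O(e^{-c\sqrt{r_k}})$. This proves \eqref{heat}.

By \eqref{one}, \eqref{growth} and \eqref{heat}, a subsequence of $H_m^k$ converges locally uniformly in $\{\sigma>0\}$ to a solution $H_m$ of the heat equation, with $|H_m|\le C(1+\sigma+|\tau|^{1/2})^\mu$.

The projection detects the local behavior, in the following sense. Translate a sequence of solutions, bounded on cylinders of size comparable to $r_k$, to points of ray $m$ at distance comparable to $r_k$ from the vertex. By Lemmas \ref{compact} and \ref{liou}(1), every limit is a constant multiple of $W_0'$. By Lemma \ref{adjlem}, the constant is the limit of the projections at these points. In particular, rigid modes with parameters $(a,\omega/r_k)$ have rescaled projections converging to $a\cdot\nu_m+\omega\sigma$.

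Write the parameters of $\xi^{k,r_k^2\tau}$ as $(a_k(\tau),\omega_k(\tau)/r_k)$. By \eqref{norm}, \eqref{growth} and \eqref{inner}, $a_k$ and $\omega_k$ are locally uniformly bounded. Let $\tau_k\to\tau$, and let $(a,\omega)$ be a limit point of $(a_k(\tau_k),\omega_k(\tau_k))$. Then \eqref{inner} yields
\begin{equation}\label{taylor}
|H_m(\tau',\sigma)-a\cdot\nu_m-\omega\sigma|\le C\sigma^\mu,\qquad\tau-\sigma^2\le\tau'\le\tau.
\end{equation}
Interior estimates give $|\partial_\sigma H_m(\tau,\sigma)-\omega|\le C\sigma^{\mu-1}$. Thus the $H_m$ satisfy the boundary conditions \eqref{bc}. The odd extension of their sum and the even extensions of their differences are ancient solutions of the heat equation of subquadratic growth. They are therefore affine in $\sigma$ and independent of $\tau$. It follows that $H_m=a_0\cdot\nu_m+\omega_0\sigma$, with constants $a_0,\omega_0$.

Subtract from $\phi^k$ the rigid mode with parameters $(a_0,\omega_0/r_k)$. This does not change $E$, and now $H_m=0$. By \eqref{taylor}, $a_k$ and $\omega_k$ tend to $0$ uniformly on $[-1,0]$. So, for any $\beta>0$, \eqref{inner} gives
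$$
|\phi^k|\le C\beta^\mu+o(1)\quad\text{in }Q_{r_k}\cap\{|x|\le\beta r_k\}.
$$
Around any sequence of points of $Q_{r_k}$ with $|x|\ge\beta r_k$, a limit of $\phi^k$ is a bounded Jacobi field of a trivial cone, or of a flat cone with zero projection. It vanishes by Lemma \ref{liou}(1), and \eqref{noconc} shows that $\phi^k\to0$ at these points. As $\beta$ is arbitrary, $\|\phi^k\|_{Q_{r_k}}\to0$. This contradicts $E(0,r_k)=1$. \qed

\end{document}
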